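\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\F{\mathbf{F}}\def\C{\mathbf{C}}\def\T{\mathbf{T}}
\def\OL{\mathcal{O}}\def\m{\mathfrak{m}}\def\p{\mathfrak{p}}\def\fa{\mathfrak{a}}\def\uu{\mathfrak{u}}
\def\CV{\mathcal{V}}\def\CS{\mathcal{S}}\def\CL{\mathcal{L}}\def\CK{\mathcal{K}}\def\EE{\mathsf{E}}
\def\eps{\epsilon}\def\rbar{\overline{r}}\def\wR{\widetilde{R}}
\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}\def\Sym{\mathrm{Sym}}
\def\ad{\mathrm{ad}}\def\ev{\mathrm{ev}}\def\Ig{\mathrm{Ig}}\def\Fitt{\mathrm{Fitt}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

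\begin{document}

\title[Minimal modularity lifting in every weight $(j,2)$]{Minimal modularity lifting for non-regular symplectic representations without weight or genericity restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Calegari and Geraghty \cite{CG} proved a minimal modularity lifting theorem for ordinary Siegel modular forms of genus two and weight $(j,2)$. They assume that $4\le j<p-1$, and that the unit root eigenvalues $\alpha,\beta$ of Frobenius at $p$ satisfy
\begin{equation}\label{generic}
(\alpha^2-1)(\beta^2-1)(\alpha-\beta)(\alpha^2\beta^2-1)\ne0
\end{equation}
in the residue field. We remove both restrictions. In characteristic zero the outcome is as follows.

\begin{theorem}\label{char0}
Let $p$ be odd and let $j\ge2$ be even. Let $r:G_\Q\to\GSp_4(\overline{\Q}_p)$ be continuous with similitude character $\eps^{1-j}$, and suppose that:
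\begin{enumerate}
\item $r|G_{\Q_p}$ is crystalline and contains an unramified Lagrangian plane.
\item $\rbar$ has big image (Assumption~\ref{big}). This holds, for example, if its image lies between $\Sp_4(\F_p)$ and $\GSp_4(\F_p)$.
\item At each prime $x\ne p$ the image of inertia is unipotent, and a generator has the same Jordan type as its reduction.
\item $\rbar$ is ordinarily modular of weight $(j,2)$ and level $N(\rbar)$; that is, the module $H_j$ below is non-zero.
\end{enumerate}
Then there is a cuspidal Siegel eigenform of weight $(j,2)$ and level $N(\rbar)$ whose spinor $L$-function has the same Euler factors as that of $r$ at all primes not dividing $N(\rbar)$, including $p$.
\end{theorem}

The parity of $j$ says only that $r$ is odd. Theorem~\ref{char0} comes from an integral statement, for which the precise definitions are in \S\S\ref{sec:def}--\ref{sec:siegel}. Let $\OL$ be the ring of integers of a finite extension $E/\Q_p$, with residue field $k$. Let $\rbar:G_\Q\to\GSp_4(k)$ have similitude character $\overline{\eps}^{1-j}$, big image, and unipotent ramification away from $p$. Suppose that $\rbar|G_{\Q_p}$ contains an unramified Lagrangian plane. We make no assumption on the action of Frobenius on this plane, whose eigenvalues we call $\alpha$ and $\beta$. Let $R_j^{\min}$ be the minimal ordinary deformation ring with similitude character $\eps^{1-j}$. Let $X$ be a compactified Siegel threefold of level $N(\rbar)$, let $\m$ be the Hecke ideal attached to $\rbar$, and put
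\[
H_j=e_{\alpha,\beta}H^0(X,\omega(j,2)(-\infty)\otimes E/\OL)_\m,
\]
where $e_{\alpha,\beta}$ is the ordinary projector of \cite{CG}.

One case needs a different definition. Call $(\rbar,j)$ \emph{exceptional} if $j=2$ and $1\in\{\alpha^2,\alpha\beta,\beta^2\}$. An ordinary lift need not then be crystalline, so it cannot be expected to occur at level prime to $p$. In this case $H_2$ denotes the corresponding module of ordinary forms on the multiplicative locus at Klingen level. In all cases, let $\T_j$ be the algebra generated by the unramified Hecke operators away from $p$ acting on $H_j$.

\begin{theorem}\label{main}
Let $p$ be odd and let $j\ge2$ be even. If $H_j\ne0$, then there is an isomorphism $R_j^{\min}\simeq\T_j$, and $H_j^\vee$ is free of rank one over $\T_j$. The condition $H_j\ne0$ depends only on $j$ modulo $p-1$.
\end{theorem}

We patch at Klingen level, with $j$ varying $p$-adically. Two further steps are needed. First, we use Fourier--Jacobi expansions to prove local-global compatibility at $p$ and to return to level prime to $p$ (Theorems~\ref{lowweight} and~\ref{descent}). The relevant Jacobi forms have weight $2$ whatever $j$ is, which is why no bound on $j$ appears. Second, when \eqref{generic} fails the local deformation ring can be singular and non-factorial, so the usual proof that the patched module is free breaks down. We prove freeness in codimension three by comparing Fitting ideals with those of a patched Hida family, and then apply Grothendieck's parafactoriality theorem (\S\ref{sec:lifting}).

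\subsection{Comparison with previous methods}
Minimal modularity lifting theorems for $\GSp_4$ in regular weight and in Hida families are due to Genestier--Tilouine \cite{GTi}, Pilloni \cite{Pil2} and Deo--Palvannan \cite{DP}. The method of patching balanced modules is that of \cite{CG0}. In \cite{CG}, the bounds on $j$ come from a vanishing theorem of Lan and Suh and from the injectivity of a theta operator, and the case $j=2$ is conditional on the vanishing of a coherent $H^2$.

Boxer, Calegari, Gee and Pilloni \cite{BCGP} replaced this vanishing by Pilloni's higher Hida theory \cite{Pil3}, and we follow them in doing so. Their lifting theorem in weight $(2,2)$ concerns characteristic zero points and requires $\alpha\ne\beta$ in $k$. The sequel \cite{BCGP2} needs residual modularity only in regular weight, but requires the unit root eigenvalues of $r$ to be distinct. Those papers allow non-minimal ramification, and the first allows totally real fields; we allow neither. Of the ramification types in \cite[Assumption~4.3]{CG} we keep only the unipotent ones, as in \cite[Theorem~1.1]{CG}.

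The doubling argument for local-global compatibility goes back to Wiese \cite{Wie} and \cite{CG0}. Our version adapts \cite[\S5]{BCGP}, where residues along the non-ordinary divisor and Fourier--Jacobi expansions are already used. For large $j$, spherical and Klingen level are compared in \cite{Pil3}. The identities among Hecke operators that we use reflect factorizations of the Hecke polynomial due to Andrianov \cite{And} and Gritsenko \cite{Gri}. The idea of studying a rank one patched module as a divisor class appears in work of Manning \cite{Man}. He determines the class by self-duality, which we do not have here.

\subsection{Abelian surfaces}
For $j=2$, condition (1) of Theorem~\ref{char0} holds for the cohomology of any abelian surface with good ordinary reduction at $p$, even if its Frobenius polynomial at $p$ is a square.

One integral statement is left open. In the exceptional case, one expects the Hecke algebra of level prime to $p$ to be the \emph{flat} deformation ring. We prove only that every characteristic zero point of that ring occurs at level prime to $p$ (Theorem~\ref{lowering}). Nor do we prove the vanishing of $H^2$ conjectured in \cite{CG}.

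\subsection{Results of Arthur}
Like \cite{CG} and \cite{BCGP}, we use Arthur's classification for $\GSp_4$ \cite{Art,GTa}; see the introduction to \cite{BCGP2} for the results on which it depends. It enters in Propositions~\ref{regular} and~\ref{balanced} and in Remark~\ref{residual}.

\section{Notation}

The prime $p$ is odd. We write $\varpi$ for a uniformizer of $\OL$, and we enlarge $E$ when convenient. Pontryagin duals are denoted by ${}^\vee$, and $G_x\supset I_x$ are decomposition and inertia groups at a prime $x$. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$. We fix a geometric Frobenius $\varphi\in G_p$ with $\eps(\varphi)=1$, and a topological generator $\gamma$ of $\Z_p^\times$.

The integer $j\ge2$ runs over a fixed even class modulo $p-1$. Let $\Lambda'$ be the local factor of $\OL[[\Z_p^\times\times\Z_p^\times]]$ whose tautological characters $\kappa,\kappa'$ reduce to $u\mapsto u^{j-2}$ and $1$. The \emph{weight} $(k_1,k_2)$ is the point $\kappa(u)=u^{k_1-2}$, $\kappa'(u)=u^{k_2-2}$. Let $\Lambda$ be the quotient on which $\kappa'=1$, and let $\p_j\subset\Lambda$ be the ideal of the weight $(j,2)$. Put
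\[
s=\kappa(\gamma)-1,\qquad \nu=\eps^{-1}\cdot(\kappa\kappa'\circ\eps)^{-1}.
\]

\section{Some commutative algebra}

Following \cite{CG0}, a finite module $M$ over a Noetherian local ring $A$ with residue field $k$ is \emph{balanced} if $\dim\mathrm{Tor}_1^A(M,k)\le\dim M\otimes_Ak$. It is then the cokernel of a square matrix of size $\dim M\otimes_Ak$.

The Fitting ideal $\Fitt_1(M)$ cuts out the locus where $M$ is not cyclic. It commutes with base change, and can only increase on passing to a quotient of $M$.

\begin{lemma}\label{fitting}
Let $P=E[[t_1,\dots,t_n]]$ and $0\ne\theta\in P$. Let $M$ be a finite $P/\theta$-module of depth at least $n-1$ which is cyclic at every generic point of its support. Then $\Fitt_1^P(M)$ contains every $\partial\theta/\partial t_i$.
\end{lemma}

\begin{proof}
We may assume $M\ne0$. By the Auslander--Buchsbaum formula, $M$ is the cokernel of a square matrix $\Psi$ over $P$. At a height one prime, the valuation of $\det\Psi$ is the length of $M$, which by cyclicity is at most the valuation of $\theta$. So $\det\Psi$ divides $\theta$. The ideal $\Fitt_1^P(M)$ is generated by the cofactors of $\Psi$, so it contains $\det\Psi$ and all its first derivatives.
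\end{proof}

\begin{lemma}\label{parafactorial}
Let $R$ be a normal complete local complete intersection. A non-zero maximal Cohen--Macaulay $R$-module $M$ which is cyclic at all primes of height at most $3$ is free of rank one.
\end{lemma}

\begin{proof}
The module $M$ is reflexive of rank one, and is free wherever it is cyclic. A generic point $\p$ of the non-free locus would have height at least $4$. A local complete intersection of dimension at least $4$ is parafactorial \cite[XI, 3.13]{SGA2}. So the line bundle defined by $M$ on the punctured spectrum of $R_\p$ is trivial. By reflexivity $M_\p$ is free, a contradiction.
\end{proof}

\section{Deformations of Galois representations}\label{sec:def}

Let $\rbar:G_\Q\to\GSp_4(k)$ be continuous with similitude character $\overline\nu=\overline\eps^{1-j}$. Suppose that $\rbar|G_p$ contains an unramified Lagrangian plane $\overline W$, on which $\varphi$ has eigenvalues $\alpha,\beta$.

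\begin{assumption}[Big image]\label{big}
The representation $\rbar$ is absolutely irreducible, and for all large $n$:
\begin{enumerate}
\item $H^i(\mathrm{Gal}(\Q(\ad^0\rbar,\zeta_{p^n})/\Q),\ad^0\rbar(1))=0$ for $i=0,1$.
\item Each simple $G_{\Q(\zeta_{p^n})}$-submodule of $\ad^0\rbar\otimes\overline k$ has a non-zero vector fixed by some $\sigma\in G_{\Q(\zeta_{p^n})}$ for which $\rbar(\sigma)$ has distinct eigenvalues.
\item If $p\le5$, there is a $\sigma\in G_\Q$ with $\overline\eps(\sigma)\ne1$ such that $\rbar(\sigma)$ has distinct eigenvalues, no two with ratio $\overline\eps(\sigma)$.
\end{enumerate}
\end{assumption}

Condition (2) is H2 of \cite[Assumption~4.1]{CG}. Condition (1) follows from H1 there, which provides a central element acting by a scalar other than $1$. If the image lies between $\Sp_4(\F_p)$ and $\GSp_4(\F_p)$, then (1) and (2) hold because $\Sp_4(\F_p)$ is enormous \cite[\S7.5]{BCGP}. For (3), take an element of order $20$ if $p=3$, and twice an element of order $13$ if $p=5$.

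If $p\le5$, we fix a large prime $x_0$ whose Frobenius is as in (3). Then $H^2(G_{x_0},\ad^0\rbar)=0$, and every lift of $\rbar$ with similitude character $\nu$ is unramified at $x_0$.

\begin{assumption}[Ramification]
At each prime of the set $S$ of primes $x\ne p$ where $\rbar$ ramifies, $\rbar(I_x)$ is unipotent.
\end{assumption}

\subsection{Global deformation rings}
For $x\in S$, a generator of $\rbar(I_x)$ has Jordan type $(2,1,1)$, $(2,2)$ or $(4)$. Outside characteristic $2$, the centralizer in $\Sp_4$ of a unipotent element is smooth, of dimension depending only on the type. So each unipotent class spreads out to a smooth homogeneous $\OL$-scheme which is open in its closure. A lift of $\rbar|G_x$ is \emph{minimal} if it is tame and sends a generator of tame inertia into this scheme. The possible images of Frobenius, with given similitude, form a torsor under the centralizer. The ring of minimal lifts is therefore formally smooth of relative dimension $10$.

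As $j-1$ is odd, there is a $\tau\in I_p$ with $\overline\nu(\tau)\ne1$. For any lift of $\rbar|G_p$, let $W$ be the summand on which $\tau-1$ is topologically nilpotent. The lift is \emph{ordinary} if $W$ is Lagrangian, $G_p$-stable and unramified. Let $R_p^\square$ be the universal ring for lifts to $\Lambda'$-algebras with similitude character $\nu$. Let $R_p$ be its quotient classifying ordinary lifts to $\Lambda$-algebras.

Let $Q$ be a finite set of further primes $x\equiv1\bmod p$ at which $\rbar(\mathrm{Frob}_x)$ has distinct eigenvalues, with a chosen symplectic ordering. Let $\Delta_Q$ be the maximal $p$-quotient of the product, over $x\in Q$, of the $\F_x$-points of the diagonal torus of $\mathrm{PGSp}_4$.

\begin{df}
Let $R_Q'$ be the universal ring for deformations of $\rbar$ to $\Lambda'$-algebras which have similitude character $\nu$, are minimal at $S$, and are unramified outside $S\cup Q\cup\{p\}$. Let $R_Q$ be its quotient classifying deformations to $\Lambda$-algebras which are also ordinary at $p$. Put $R^{\min}=R_\emptyset$ and $R_j^{\min}=R^{\min}/\p_j$.
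\end{df}

At $x\in Q$ every deformation is a sum of characters. This makes $R_Q'$ an $\OL[\Delta_Q]$-algebra whose quotient by the augmentation ideal is $R'_\emptyset$. A framing at $p$ adds $10$ variables.

\begin{prop}\label{tw}
There is a $q\ge2$ with the following property. For each $n$ there is a set $Q_n$ as above, consisting of $q$ primes $x\equiv1\bmod p^n$ outside any given finite set, such that $R'_{Q_n}$, framed at $p$, is a quotient of $R_p^\square[[x_1,\dots,x_{2q-4}]]$.
\end{prop}

\begin{proof}
In Wiles' formula, each prime of $Q$ contributes $2$, each prime of $S$ contributes $0$, and the infinite place contributes $-4$. So the relative tangent space has dimension $2\#Q-4$ plus that of the dual Selmer group, which has no condition at $p$ and consists of classes trivial at $Q$. By Assumption~\ref{big}(1), a non-zero class stays non-zero over $\Q(\ad^0\rbar,\zeta_{p^n})$. By (2) and the usual Chebotarev argument \cite[Prop.~5.6]{Pil2}, it is then non-trivial at infinitely many admissible primes. It suffices to take $q$ at least the dimension of the dual Selmer group for $Q=\emptyset$.
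\end{proof}

\subsection{The ordinary ring at $p$}

\begin{lemma}\label{cocycles}
Let $A$ be a complete Noetherian local ring with residue field finite over $\F_p$ or $\Q_p$. Let $D$ be a finite free $A$-module with an unramified action of $G_p$, let $\chi:\Z_p^\times\to A^\times$ be a character, and put $\uu=D(1)\otimes(\chi\circ\eps)$. Suppose that $I_p$ acts non-trivially on the reduction of $\uu$. Then there are linear isomorphisms, functorial in the complete local $A$-algebra $A'$,
\begin{gather*}
Z^1(G_p,\uu_{A'})\simeq D_{A'}\oplus H^1(G_p,\uu_{A'}),\\
H^1(G_p,\uu_{A'})\simeq\{(y,z)\in D_{A'}^2:(\varphi-1)y+(\chi(\gamma)-1)z=0\}.
\end{gather*}
\end{lemma}

\begin{proof}
Choose $g\in I_p$ with $g-1$ invertible on $\uu$. Each class has a unique cocycle vanishing at $g$, which gives the first isomorphism.

The complex $R\Gamma(G_p,\uu)$ is perfect and commutes with base change. It has no residual $H^0$, so it is represented by a map $P^1\to P^2$ of finite free modules. By local duality the cokernel is $\uu(-1)_{G_p}$. By the Euler characteristic formula, the ranks differ by the rank of $D$. The map $(\varphi-1,\chi(\gamma)-1):D^2\to D$ has the same two properties. Over a local ring, a map of finite free modules is the direct sum of the minimal presentation of its cokernel, an isomorphism, and a map $A^i\to0$. Hence the two complexes are homotopy equivalent.
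\end{proof}

Write $\phi$ for the action of $\varphi$ on $W$, and $t,d$ for its trace and determinant. Let $\mathcal X$ be the $\OL$-scheme of quadruples $(\phi,y,z,s)$, with $\phi\in\GL_2$, with $y,z$ symmetric $2\times2$ matrices and $s$ a scalar, such that
\[
\phi y\phi^{\mathsf t}-y+sz=0 .
\]

\begin{prop}\label{localring}
The ring $R_p$ is a power series ring in $6$ variables over a completed local ring of $\mathcal X$. It is a normal $\OL$-flat complete intersection of dimension $15$. The singular points of $\Spec R_p$ at which $p=0$ or $\phi$ is scalar form a set of codimension at least $4$.
\end{prop}

\begin{proof}
An ordinary lift is given by the position of $W$ ($3$ variables), by $\phi$, and by a cocycle with values in $\Sym^2W\otimes\nu^{-1}$. The first claim thus follows from Lemma~\ref{cocycles}.

We now work in a geometric fibre of $\mathcal X$ over $\OL$. The Jacobian of the three equations drops rank exactly when there is a symmetric matrix $\xi\ne0$ with
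\[
s=0,\qquad \phi^{\mathsf t}\xi\phi=\xi,\qquad y\xi=0,\qquad \mathrm{tr}(z\xi)=0 .
\]
Choosing successively the line $[\xi]$, then $y$, $\phi$ and $z$, we get the following dimensions.
\[
\begin{array}{l|cccc}
&[\xi]&y&\phi&z\\ \hline
\xi\text{ of rank }2&2&0&1&2\\
\xi\text{ of rank }1,\ y=0&1&0&2&2\\
\xi\text{ of rank }1,\ y\ne0&1&1&1&2
\end{array}
\]
In the last row $\phi$ fixes both $y$ and $\xi$, so it is triangular with eigenvalues $\pm1$. The Jacobian therefore drops rank in dimension at most $5$. If $\phi$ is scalar, then $\phi=\pm1$ and the dimension is at most $4$. Every component of the fibre has dimension at least $8$. So the fibres are normal complete intersections of dimension $8$, the scheme $\mathcal X$ is flat of dimension $9$, and the remaining claims follow.
\end{proof}

\subsection{Adding a Frobenius eigenvalue}
Let $R_p^W$ be the quotient of $R_p^\square$ over which $W$ is Lagrangian and $G_p$-stable. Over $R_p^W[U]/(U^2-tU+d)$, define characters of $G_p$ by
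\[
\chi_1(\varphi)=U,\quad \chi_1|I_p=1,\qquad \chi_2(\varphi)=t-U,\quad\chi_2|I_p=(\kappa'\circ\eps)^{-1}.
\]
Let $B$ be the quotient of this ring by the relations
\begin{equation}\label{borel}
\det(g|W)=\chi_1\chi_2(g),\qquad (g-\chi_1(g))(\phi-t+U)=0\ \text{ on }W\qquad(g\in G_p).
\end{equation}
The ring $\wR_p=R_p[U]/(U^2-tU+d)$ is a quotient of $B$.

\begin{df}
Consider a closed point of $\Spec R_p[1/p]$ at which $\phi$ is not scalar, and let $c$ be its extension class. The point is \emph{special} if $s=0$, $\det(\Sym^2\phi-1)=0$, and
\[
c\in H^1(G_p,\ell\ell'(1))\subset H^1(G_p,\Sym^2W(1))
\]
for some $\phi$-stable lines $\ell,\ell'\subset W\otimes\overline E$, possibly equal, such that either $\phi$ acts non-trivially on $\ell\ell'$ or both eigenvalues of $\phi$ lie in $\{\pm1\}$.
\end{df}

\begin{lemma}\label{special}
A locally closed subset of $\Spec R_p[[x_1,\dots,x_g]][1/p]$ whose closed points all lie over special points has codimension at least $4$.
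\end{lemma}

\begin{proof}
A non-scalar $\phi$ has at most two stable lines. The space $H^1(G_p,\ell\ell'(1))$ has dimension $2$ if $\phi$ is trivial on $\ell\ell'$, and dimension $1$ otherwise. The locus $\det(\Sym^2\phi-1)=0$ in $\GL_2$ has dimension $3$, and the locus where both eigenvalues are $\pm1$ has dimension $2$. By the fibre dimension inequality, our subset has dimension at most $4+6+g$. The ambient dimension is $14+g$.
\end{proof}

\begin{prop}\label{hypersurface}
Let $x$ be a closed point of $\Spec R_p[1/p]$ at which $\phi$ is not scalar, and which is not special. Enlarge $E$ so that the points of $\wR_p$ above $x$ are rational. For one such point $\tilde x$, there is an isomorphism $\widehat B_{\tilde x}\simeq E[[t_1,\dots,t_{17}]]/(\theta)$ such that some $\partial\theta/\partial t_i$ has non-zero image in $(\wR_p\otimes_{R_p,x}E)_{\tilde x}$.
\end{prop}

\begin{proof}
Let $\tilde x$ be any point above $x$. Over $\widehat B_{\tilde x}$, the matrix $\phi-t+U$ has determinant zero and a unit entry, so its image is a line $\ell$. By \eqref{borel}, $G_p$ acts on $\ell$ and $W/\ell$ by $\chi_1$ and $\chi_2$. Thus $\widehat B_{\tilde x}$ classifies lifts of the representation $r_x$, together with its symplectic flag, for which $\chi_1$ is unramified and $\nu(\varphi)=1$. These two conditions single out one lift in each class of twists. So $\widehat B_{\tilde x}$ is a power series ring in $4$ variables over the ring of lifts to the Borel subgroup of $\mathrm{PGSp}_4$, whose Lie algebra $\mathfrak b$ has dimension $6$.

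If $s\ne0$ at $x$, no constituent of $\mathfrak b$ is cyclotomic, so $H^2(G_p,\mathfrak b)=0$. Then $\widehat B_{\tilde x}$ is smooth of dimension $4+12$, and we take $\theta=t_{17}$.

Suppose that $s=0$ at $x$. The action on $\ell^\perp/\ell$ maps our Borel subgroup onto that of $\mathrm{PGL}_2$. Under $\ad^0r_x=\Sym^2r_x\otimes\nu^{-1}$, the Lie algebra of the kernel is $\mathfrak n=\ell\cdot r_x\otimes\nu^{-1}\simeq r_x\otimes\chi_1\nu^{-1}$. We claim that $H^2(G_p,\mathfrak n)=0$.

If not, then by duality $r_x$ contains the character $\chi_1\eps^{-1}$. This line maps isomorphically to the annihilator, in $r_x/W=W^*(-1)$, of a stable line $\ell'\subset W$. Hence $c\in H^1(G_p,\ell'^2(1))$, and the eigenvalues of $\phi$ on $\ell$ and $W/\ell'$ have product $1$. In particular $\det(\Sym^2\phi-1)=0$. If the eigenvalue on $\ell'$ is $\pm1$, the same relation shows that both eigenvalues are $\pm1$. So $x$ is special, which proves the claim.

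It follows that $\widehat B_{\tilde x}$ is formally smooth, of relative dimension $4+8$, over the ring of triangular lifts of the projective representation $\ell^\perp/\ell$. We apply Lemma~\ref{cocycles} to the universal deformation of the character $\chi_2^2\nu^{-1}$. This gives a presentation in $17$ variables with
\[
\theta=(b^2-1)y_0+s_0z_0,\qquad b=t-U.
\]
Here $b,s_0,y_0,z_0$ are, up to translation, among the variables, and $(y_0,z_0)$ is the extension class of $\ell^\perp/\ell$.

Suppose that the conclusion fails at every $\tilde x$. Then $\partial\theta/\partial y_0=b^2-1$ vanishes in $\wR_p\otimes_{R_p,x}E=E[b]/(b^2-tb+d)$. So $\phi$ has eigenvalues $1$ and $-1$, with eigenlines $\ell$ and $\ell'$, say. The derivatives with respect to $b$ and $s_0$ show that $y_0=z_0=0$ at both points $\tilde x$. Thus $c$ dies in the cohomology of both $(W/\ell)^2(1)$ and $(W/\ell')^2(1)$. Then $c\in H^1(G_p,\ell\ell'(1))$ and $x$ is special, a contradiction.
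\end{proof}

\section{Siegel threefolds}\label{sec:siegel}

\subsection{Level structure}
For $x\in S$, let $K_x$ be the paramodular, Klingen or Iwahori subgroup according as the Jordan type is $(2,1,1)$, $(2,2)$ or $(4)$. Take $K_x$ hyperspecial elsewhere. This is what we mean by level $N(\rbar)$. If $p\le5$, we also impose Iwahori level at $x_0$. Call the resulting group $K$.

The group $K$ has a neat normal subgroup of index prime to $p$. If $p\le5$, use the pro-$x_0$ Iwahori subgroup. If $p\ge7$, use principal level at a large prime $x$ with $x^4\not\equiv1\bmod p$. Cohomology at level $K$ means the invariant direct summand of cohomology at this neat level.

Let $K_0(Q)\subset K$ have Iwahori level at $Q$, and let $K_1(Q)$ be the kernel of $K_0(Q)\to\Delta_Q$. All these groups contain the scalars $\widehat\Z^\times$. At any of these levels, let $X/\OL$ be a smooth toroidal compactification with boundary $\infty$, and let $A$ be the semi-abelian scheme over it. Put $\omega=\det\omega_A$ and $\omega(j,2)=\Sym^{j-2}\omega_A\otimes\omega^2$.

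The Hecke operators $T_{x,i}$ at good primes $x\ne p$ are normalized as in \cite[\S5.5]{CG}. Let $\m$ be the maximal ideal of $\Lambda'[T_{x,i}]$ modulo which the Hecke polynomials are the characteristic polynomials of the $\rbar(\mathrm{Frob}_x)$. At $x_0$ and at the primes of $Q$, we also localize at the eigenvalues of the Iwahori operators $U_{x,i}$ given by a fixed ordering of the Frobenius eigenvalues. We keep the notation $\m$ for this.

\subsection{$p$-adic forms and Hecke operators at $p$}\label{sec:operators}
Let $\Ig_n$ be the \'etale formal scheme over the $p$-adic completion of $X$ which classifies embeddings $\mu_{p^n}\to A$. Its image is the locus of $p$-rank at least one. Put
\[
\CS=H^0(X^{\mathrm{ord}},\omega(j,2)(-\infty)\otimes E/\OL),\qquad
\CV=\varinjlim_nH^0(\Ig_n,\omega^2(-\infty)\otimes E/\OL).
\]
Define $\CV^\circ$ like $\CV$, but over the ordinary locus. Define $\CV'$ like $\CV^\circ$, adding a trivialization of $A[p^n]^0/\mu_{p^n}$. We keep only the direct factors which are $\Lambda'$-modules. Then $\CV\subset\CV^\circ\subset\CV'$, and $\CV^\circ$ is the part of $\CV'$ on which $\kappa'=1$. Subcanonical automorphic bundles have no higher cohomology on the ordinary locus \cite{LS}, so $\CS$ is divisible.

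We take Fourier expansions at all cusps of a cover of principal level $N$ prime to $p$. A cusp carries a lattice $L\simeq\Z^2$, the cocharacter group of the torus, and a level $N$ structure. The latter is transported along $p$-power isogenies and omitted from the notation. A quadratic form $f$ on $L$ is \emph{integral} if it takes values in $\frac1N\Z$.

A form $F\in\CS$ has coefficients $a(L,f)$, which are homogeneous polynomials of degree $j-2$ on $L$. A form $G\in\CV^\circ$ has scalar coefficients $b(L,f,v)$, which are $p$-adically locally constant in $v\in L\smallsetminus pL$. In both cases the coefficients determine the form, and vanish unless $f$ is integral and positive definite. Since the level contains the scalars, they are invariant under the isomorphism $p:(L,f)\to(pL,f/p^2)$. Pulling back differentials to $\mu_{p^n}$ gives a map
\[
\ev:\CS\to\CV^\circ[\p_j],\qquad b(L,f,v)=a(L,f)(v),
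\]
which sends forms defined on all of $X$ into $\CV$.

Below, $L'$ runs over the sublattices of index $p$ in $L$, and $L_v=\Z v+pL$. We describe an operator by the new coefficient at an \emph{integral} $f$. On both $\CS$ and $\CV^\circ$, the operator $U$ takes the coefficient at $pf$, and $V$ takes the coefficient at $f/p$. The operator $X_2$ multiplies by one less than the number of isotropic lines of $f$ modulo $p$. Further,
\begin{gather*}
Za(L,f)(u)=\sum_{L'}a(L',f/p)(pu),\\
Z'b(L,f,v)=\sum_{L'\not\ni v}b(L',f/p,pv),\qquad Z''b(L,f,v)=b(L_v,f/p,v).
\end{gather*}
Substitutions $(L,f)\mapsto(L',p^if)$ preserve $p$-adic modular forms on the Igusa tower. Indeed, for $i\ll0$ they are pullbacks along canonical isogenies, and $U$, the normalized trace of Frobenius, raises $i$ by one.

The spherical operators $T=T_{p,1}$ and $Q_2=pT_{p,2}+(p+p^3)T_{p,0}$ commute, and are given by
\begin{equation}\label{spherical}
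T=U+Z+p^{j-1}V,\qquad Q_2=UZ+p^{j-2}X_2+p^{j-1}(ZV+1);
\end{equation}
see \cite{And} and \cite[Lemmas~8.3 and~8.4]{CG}. The Euler factor at $p$ is the inverse of
\[
1-TY+Q_2Y^2-p^{j-1}TY^3+p^{2j-2}Y^4.
\]
At Klingen level we put
\[
U_1=U+Z',\qquad U_2=UZ',\qquad V_1=Z''+pV,\qquad V_2=Z''V .
\]
Thus $U_2$ is the normalized operator of $\mathrm{diag}(p^2,p,p,1)$, and $U,U_2$ are the restrictions of Hida's operators on $\CV'$. Let $J$ be the formal operator which keeps only the coefficients with $p\nmid f(v)$.

\begin{lemma}\label{identities}
\begin{enumerate}
\item The operators $U$ and $Z'$ commute with $U_2$, and $U^2-UU_1+U_2=0$.
\item We have $U_2V_1=pU_1$, $U_2V_2=p$, $U_2J=0$, and $U_1V_1-J\equiv UZ''+X_2\bmod p$.
\item We have
\[
\ev\,T=(U_1+p^{j-2}V_1)\,\ev,\qquad \ev\,Q_2=\bigl(U_2+p^{j-2}(U_1V_1-J)+p^{2j-3}V_2\bigr)\,\ev .
\]
\item Let $G\in\CV^\circ[\p_j]$, with $j=2$ or $\varpi G=0$. For large $n$, the coefficients of $U_2^nG$ depend only on $v$ modulo $pL$.
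\end{enumerate}
\end{lemma}

\begin{proof}
The form $f/p$ is integral on $L'$ exactly when $L'/pL$ is isotropic. There are $p$ lattices $L'\not\ni v$, and each has $L'_{pv}=pL$. Substitution now gives (1), as well as
\[
UV=1,\quad U_2V=Z',\quad U_2Z''=pU,\quad Z'Z''=X_2+J,\quad \ev\,Z=(Z'+p^{j-2}Z'')\,\ev .
\]
These imply (2) and (3). For (4), let $i\ge1$. Changing $v$ by an element of $p^iL$ changes $pv$ by a scalar in $1+p^i\Z_p$ and an element of $p^{i+1}L'$. So $U_2$ lowers the level from $p^{i+1}$ to $p^i$.
\end{proof}

By (2) and (3), the map $\ev:\CS\to\CV^\circ[\p_j][1/U_2]$ commutes with $T$ and $Q_2$, provided we let them act on the target by
\begin{equation}\label{satake}
T=U_1+p^{j-1}U_1U_2^{-1},\qquad Q_2=U_2+p^{j-1}U_1^2U_2^{-1}+p^{2j-2}U_2^{-1}.
\end{equation}

\subsection{The theorems of Hida and Pilloni}
Let $e'$ and $e$ be the ordinary projectors for $UU_2$ and $U_2$ respectively.

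\begin{theorem}[{\cite[Theorem~1.1]{Hid}, \cite[\S\S7--8]{Pil1}}]\label{hida}
The module $(e'\CV')^\vee$ is finite free over $\Lambda'$. For $k_1\gg k_2\gg0$, its fibre over $E$ at the weight $(k_1,k_2)$ is dual to the space of ordinary cusp forms of that weight with Iwahori level at $p$.
\end{theorem}

Let $Y=\Ig_\infty/\Z_p^\times$. Let $\Omega$ be the sheaf of $\Lambda$-modules on $Y$ obtained by twisting $\omega^2(-\infty)$ by the torsor $\Ig_\infty$ through $\kappa$.

\begin{theorem}[{\cite[Theorem~1.1 and Part~II]{Pil3}}]\label{pilloni}
The operator $U_2$ is locally finite on the cohomology of the sheaves $\Omega/\m_\Lambda^n$. The complex $C^\bullet=eR\Gamma(Y,\Omega)$ is perfect over $\Lambda$, of amplitude $[0,1]$. For every $j\ge2$ there is a Hecke equivariant quasi-isomorphism
\[
C^\bullet\otimes^{\mathbf L}_\Lambda(\Lambda/\p_j)[1/p]\simeq eR\Gamma(X_{\mathrm{Kli}}(p)_E,\omega(j,2)(-\infty)),
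\]
where $X_{\mathrm{Kli}}(p)$ has Klingen level at $p$.
\end{theorem}

\begin{df}
At level $K_1(Q)$, put $H_Q=(e\CV)_\m$ and $H_Q'=(e'\CV')_\m$. Let $M_Q$ and $M_Q'$ be their duals, and let $\T_Q$ and $\T'_Q$ be the images of $\Lambda'[\Delta_Q][T_{x,i}]$ acting on them. At level $K$, let $e_{\alpha,\beta}$ denote localization at $(\varpi,T-\alpha-\beta,Q_2-\alpha\beta)$, and define $H_j$ as in the introduction. In the exceptional case this means
\[
H_2=eH^0(\Ig_1/\F_p^\times,\omega^2(-\infty)\otimes E/\OL)_\m ,
\]
which equals $H_\emptyset[\p_2]$ by Lemma~\ref{identities}(4).
\end{df}

\section{Galois representations associated to modular forms}

\subsection{Cohomological weights}

\begin{prop}\label{regular}
Let $\pi$ be a cuspidal automorphic representation contributing to the fibre of $M'_Q$ at a weight $k_1\gg k_2\gg0$.
\begin{enumerate}
\item Its Galois representation $r_\pi$ defines a point of $R'_Q$, compatibly with $\Lambda'[\Delta_Q]$.
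\item The restriction $r_\pi|G_p$ preserves a symplectic flag. The first character is unramified and sends $\varphi$ to $U$. The second is $\eps^{2-k_2}$ on inertia and sends $\varphi$ to $U_2/U$.
\item The corresponding generalized eigenspace of the $T_{x,i}$ in this fibre has dimension one.
\end{enumerate}
\end{prop}

\begin{proof}
As $\rbar$ is irreducible, $\pi$ is of general type. By \cite{Art,GTa}, the cuspidal representations with the same unramified eigenvalues lie in one packet, and each has multiplicity one. The representation $r_\pi$ is symplectic, satisfies (2), and satisfies local-global compatibility, and the local components of $\pi$ are essentially tempered; see \cite[Prop.~6.8]{CG}, \cite{Mok} and \cite[\S2.7]{BCGP}. The similitude character is $\eps^{3-k_1-k_2}$ because the level contains the scalars.

Let $x\in S$. Since $\pi_x$ has Iwahori-fixed vectors, $r_\pi(I_x)$ is unipotent, and its monodromy has rank at least that of $\rbar$. We read off the tempered possibilities from \cite[Tables A.7 and A.15]{RS}. For paramodular $K_x$ the type is IIa. For Klingen $K_x$ it is IIIa, Va or VIa. For Iwahori $K_x$ it is IVa. In each case the Jordan type is that of $\rbar$, the space $\pi_x^{K_x}$ is a line, and no other member of the packet has $K_x$-fixed vectors.

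At $x_0$ and at the primes of $Q$, the component $\pi_x$ is an irreducible principal series. Its invariants are a sum of eight lines, one for each ordering of the Frobenius eigenvalues. Localization at $\m$ selects one line, on which $\Delta_Q$ acts as in (1). At $p$, the Hecke parameters have valuations $0$, $k_2-2$, $k_1-1$, $k_1+k_2-3$. So $\pi_p$ is an irreducible unramified principal series with exactly one ordinary line.
\end{proof}

\begin{theorem}\label{highweight}
There is a surjection $R'_Q\to\T'_Q$ of $\Lambda'[\Delta_Q]$-algebras matching Frobenius polynomials with Hecke polynomials. After a choice of framing, it extends to a map $B\to\T'_Q[U]$, under which $d$ maps to $U_2$.
\end{theorem}

\begin{proof}
By Theorem~\ref{hida} and Proposition~\ref{regular}(3), the ring $\T'_Q[U,U_2]$ embeds in a product of fields indexed by the representations $\pi$. The $r_\pi$ glue to a symplectic representation over $\T'_Q$, as in \cite[Theorem~6.13]{CG}. Minimality at $S$, the conditions on $W$, the relations \eqref{borel}, and the equalities $t=U+U_2/U$ and $d=U_2$ are closed conditions. They hold for each $\pi$ by Proposition~\ref{regular}.
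\end{proof}

\subsection{Low weights}

\begin{theorem}\label{lowweight}
We have $H_Q\subset H'_Q$, and the surjection $R'_Q\to\T_Q$ factors through $R_Q$. The operators $U_1$ and $U_2$ act on $H_Q$ as $t$ and $d$. There is a $B$-linear, Hecke equivariant surjection
\[
M'_Q\to M_Q\otimes_{R_p}\wR_p .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{doubling} below, $U_1$ preserves $H_Q$, and the map $(G,G')\mapsto G+UG'$ is injective on $H_Q\oplus H_Q$. The relation $U^2-UU_1+U_2=0$ shows that its image is $U$-stable. On that image $U$ acts by a companion matrix with invertible determinant $U_2$. Hence the image lies in $H'_Q$.

Let $g\in I_p$. By \eqref{borel}, we have $(g-1)(\phi-t)+(g-1)U=0$ as $2\times2$ matrices over $\T'_Q[U]$. Apply any entry of this identity to $G\in H_Q$. The injectivity above shows that the entries of $g-1$ kill $G$. So $W$ is unramified over $\T_Q$.

Comparing the two quadratic relations for $U$ gives $U_1=t$ on $H_Q$. Thus $H_Q\oplus UH_Q=H_Q\otimes_{R_p}\wR_p$. Finally we dualize, using the isomorphism $\wR_p\simeq\mathrm{Hom}_{R_p}(\wR_p,R_p)$ given by the coefficient of $U$.
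\end{proof}

\section{Properties of cohomology groups}

The cover $X_{K_1(Q)}\to X_{K_0(Q)}$, formed with a single cone decomposition, is \'etale with group $\Delta_Q$. Indeed, the inertia groups along the boundary come from unipotent elements, whose image in $\Delta_Q$ is trivial. Let $H_Q^{\mathrm{sph}}=H^0(X_{K_1(Q)},\omega(j,2)(-\infty)\otimes E/\OL)_\m$.

\subsection{Taylor--Wiles primes}

\begin{lemma}\label{nonew}
The $\Delta_Q$-invariants of $H_Q$, $H'_Q$ and $H_Q^{\mathrm{sph}}$ are isomorphic to $H_\emptyset$, $H'_\emptyset$ and $H^{\mathrm{sph}}_\emptyset$. These isomorphisms are compatible with one another and with all Hecke operators away from $Q$.
\end{lemma}

\begin{proof}
We use the argument of Khare and Thorne; see \cite[\S2.4]{BCGP}. The invariants are the corresponding modules at level $K_0(Q)$. Let $x\in Q$. As $x\equiv1\bmod p$, the Iwahori--Hecke algebra over $k$ is the group algebra of the extended affine Weyl group. The finite Weyl group permutes freely the eight systems of eigenvalues of the $U_{x,i}$ attached to $\rbar(\mathrm{Frob}_x)$. So, in any finite module over $k$ supported on these systems, the spherical vectors project bijectively onto each of the eight generalized eigenspaces. The index of the Iwahori subgroup is prime to $p$, so both sides are exact functors of the module. The same statement therefore holds for unions of finite modules over $\OL$. Finally, omitting the $T_{x,i}$ with $x\in Q$ does not change the localizations at level $K$, by the Chebotarev density theorem.
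\end{proof}

\subsection{The balanced property}

\begin{prop}\label{balanced}
The module $M'_Q$ is finite free over $\Lambda'[\Delta_Q]$. The module $M_Q$ is finite and balanced over $\Lambda[\Delta_Q]$.
\end{prop}

\begin{proof}
Let $Y$ and $C^\bullet$ be taken at level $K_0(Q)$, and put $A=\Lambda[\Delta_Q]$. The tower $\Ig_\infty$ at level $K_1(Q)$ is Galois over $Y$ with group $\Z_p^\times\times\Delta_Q$. By \'etale descent,
\[
R\mathrm{Hom}_A\bigl(k,R\Gamma(\Ig_\infty,\omega^2(-\infty)\otimes E/\OL)\bigr)=R\Gamma(Y,\Omega\otimes_\Lambda k),
\]
compatibly with Hecke operators. The terms of low degree give
\[
\mathrm{Hom}_A(k,H_Q)=H^0(C^\bullet\otimes^{\mathbf L}k)_\m,\qquad
\mathrm{Ext}^1_A(k,H_Q)\hookrightarrow H^1(C^\bullet\otimes^{\mathbf L}k)_\m .
\]
It thus suffices to show that $C^\bullet_\m$ has Euler characteristic zero. By Theorem~\ref{pilloni}, this can be checked on classical cohomology over $\C$. There, each finite part $\pi^\infty$ belonging to the non-Eisenstein ideal $\m$ occurs in $H^0$ and $H^1$ with the same multiplicity. This is shown in the proof of \cite[Theorem~7.11]{CG}, by an argument that does not depend on the level.

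For $M'_Q$ we apply the same descent on the ordinary locus. There $H^1$ vanishes, so $\mathrm{Ext}^1(k,H'_Q)=0$.
\end{proof}

\section{Fourier--Jacobi expansions of Siegel modular forms}

\subsection{Jacobi forms}
At principal level $N$, each boundary stratum of toric rank one is a universal elliptic curve $\EE\to C$ over an affine modular curve \cite[Chapters~IV and~V]{FC}. On $\EE$ there is an exact sequence $0\to\omega\to\omega_A\to\OL_\EE\to0$. The conormal bundle $\CL$ is symmetric, rigidified, and ample over $C$.

A \emph{Jacobi form} of weight $w$ and index $m>0$ will mean a section of $\CL^m\otimes\omega^w\otimes E/\OL$ above the ordinary locus of $C$. For a \emph{vector valued} Jacobi form, replace $\omega^w$ by $\omega(j,2)$. A Jacobi form is \emph{regular} if it extends over the supersingular points; we impose no condition at the cusps. These bundles have no higher direct images on $C$. So regular forms lift to characteristic zero, and the projection $\ev:\omega(j,2)\to\omega^2$ is surjective on regular forms.

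A \emph{series} is a collection of Jacobi forms, one for each stratum and index, with poles of bounded order and killed by a fixed power of $\varpi$. We require it to be invariant under the scalars $(\Z/N)^\times$. These permute the strata with stabilizers $\{\pm1\}$, so taking invariants is exact. A \emph{polar part} is a series modulo regular series. Regular series form a divisible module, so a polar part killed by $\varpi$ is represented by a series over $k$.

A cusp $L$ and a primitive vector $v\in L$ determine a stratum and a cusp of $C$. The Fourier--Jacobi expansion of $F\in\CS$ is a vector valued series, whose term of index $m$ collects the $a(L,f)$ with $Nf(v)=m$. Along the whole stratum, $v$ embeds $\mathbf G_m$ in $A$, and so gives a section of $\Ig_n$ over its formal neighbourhood. Thus $G\in\CV^\circ$ has a series of weight $2$, with Fourier coefficients $b(L,f,v)$.

\begin{lemma}\label{test}
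A form $F\in\CS$ extends to $X$ if and only if its series is regular. A form $G\in\CV^\circ$ lies in $\CV$ if and only if the series of all its $\Z_p^\times$-translates are regular.
\end{lemma}

\begin{proof}
The open threefold over $k$ is the union of the locus of Jacobians of smooth curves and the locus of products. Both are affine, so it contains no complete surface. Hence every component of the non-ordinary divisor meets the boundary, necessarily in toric rank one. Over the locus of $p$-rank one, $\Ig_n$ is a $(\Z/p^n)^\times$-torsor. So the expansions test regularity at a point of every component of the divisor. By smoothness, this suffices.
\end{proof}

On vector valued series, define
\[
\widetilde U_2a(L,f)(u)=\sum_{L'\not\ni v}a(L',f)(pu),\qquad \widetilde V_2a(L,f)(u)=a(L_v,f/p^2)(pu).
\]
Then $UZ=\widetilde U_2+U^2\widetilde V_2$.

\begin{lemma}\label{regularops}
The operators $U_1,U_2,V_1,V_2$ preserve regular series of weight $2$. The operators $T,Q_2,\widetilde U_2,\widetilde V_2$ preserve regular vector valued series. Moreover $V_2$ and $\widetilde V_2$ do not increase the order of a pole, and $U_2$ is given on forms of index $p^2m$ by the trace map
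\[
[p]_*(\Omega^1_{\EE/C}\otimes[p]^*\CL^m)\otimes\omega\to\Omega^1_{\EE/C}\otimes\CL^m\otimes\omega .
\]
\end{lemma}

\begin{proof}
In characteristic zero, each of these operators is a combination of double cosets of the Jacobi group in the Klingen parabolic \cite{Gri}. It therefore acts on Jacobi forms over all of $C$. In weight $2$, the operators $V_1$ and $V_2$ are the index raising operators $V_p$ and $U_p$ of \cite[\S4]{EZ}, and $U_1$ and $U_2$ are multiples of their adjoints. The formulae of \S\ref{sec:operators} have integral coefficients. By the $q$-expansion principle, the operators preserve regular forms over $\OL$, and hence regular forms with coefficients in $E/\OL$.

The operators $V_2$ and $\widetilde V_2$ come from the centre of the Klingen Levi subgroup, so they are $\OL_C$-linear. The last claim can be checked over $\C$, where the trace is $p^{-1}$ times the sum over the $p^2$ preimages of a point. Summing over $\mu_p$ cancels the factor $p^{-1}$ and selects the integral $f$. The remaining sum is the sum over $L'\not\ni v$.
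\end{proof}

Let $h$ be the Hasse invariant on $C_k$. It has simple zeros and $q$-expansion $1$.

\begin{lemma}\label{cartier}
Let $\psi$ be a Jacobi form over $k$ of weight $w$ and index $pm$.
\begin{enumerate}
\item If $\psi$ has poles of order at most $n$, then $U\psi$ has poles of order at most $\lceil(n+3-w)/p\rceil$.
\item If $w=2$ and both $\psi$ and $U\psi$ are regular, then the Cartier operator of each supersingular fibre $\EE_x$ kills $\psi|\EE_x$.
\item Every Jacobi form over $k$ of weight $2$ with at most simple poles is $U$ of a regular form.
\end{enumerate}
\end{lemma}

\begin{proof}
The Kodaira--Spencer isomorphism identifies $\Omega^2_{\EE/k}$ with $\omega^3$. The Cartier operator $\mathcal C$ of the surface $\EE$ maps $\Omega^2\otimes\mathcal M^p$ to $\Omega^2\otimes\mathcal M$ for any line bundle $\mathcal M$. We form it over $\F_p$ and extend it $k$-linearly. On Fourier expansions it extracts the exponents divisible by $p$. Taking $\mathcal M=\CL^m\otimes\omega^{w-3}$, we find
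\[
U\psi=\mathcal C(h^{w-3}\psi).
\]
Since $\mathcal C(h^p\eta)=h\,\mathcal C(\eta)$, this gives (1). For (2), the form $\psi/h$ has logarithmic poles, and $\mathcal C$ commutes with residues.

For (3), let $D$ be the divisor of $h$. We need $\mathcal C:\Omega^2(D)\otimes\mathcal M^p\to\Omega^2(D)\otimes\mathcal M$ to be surjective on sections. It is the trace of the relative Frobenius $\mathrm{Fr}:\EE\to\EE^{(p)}$, followed by the logarithmic Cartier operator of $C$ twisted by a vector bundle. The second map is surjective because $C$ is affine. On a fibre, the first is a surjection of sheaves whose kernel is a quotient of $\mathrm{Fr}_*\CL^{pm}$. This kernel has no $H^1$, so the first map is also surjective on sections.
\end{proof}

\subsection{Doubling}

\begin{theorem}\label{doubling}
The operator $U_1$ preserves $e\CV$. The map $e\CV\oplus e\CV\to\CV^\circ$ given by $(G,G')\mapsto G+UG'$ is injective.
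\end{theorem}

\begin{proof}
The first claim follows from Lemmas~\ref{test}, \ref{regularops} and~\ref{identities}(1). For the second, it suffices to show that if $G\in\CV[\varpi]$ and $UG\in\CV$, then $U_2G=0$.

Let $\psi$ be a term of index $p^2m$ in the series of $G$. On a supersingular fibre, $[p]$ factors through Frobenius. By Lemma~\ref{cartier}(2) the trace of Frobenius kills $\psi|\EE_x$, and hence so does the trace of $[p]$. By Lemma~\ref{regularops}, $h^{-1}U_2\psi$ is then regular, of weight $3-p\le0$. Its Fourier expansions at all cusps are supported on positive definite forms. So its restriction to any torsion section of order prime to $p$ is an elliptic cusp form of weight at most $0$, and vanishes. These sections are Zariski dense, so $U_2\psi=0$.
\end{proof}

\subsection{Returning to level prime to $p$}
Put $\delta=1$ if $j\ge4$, and
\[
\delta=(Q_2-1)\bigl((Q_2+1)^2-T^2\bigr)\quad\text{if }j=2.
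\]

\begin{theorem}\label{descent}
For every $n$, the kernel and cokernel of
\[
\ev:H^0(X,\omega(j,2)(-\infty)\otimes E/\OL)[\varpi^n][1/Q_2]\to e\CV[\p_j,\varpi^n]
\]
are killed by $\delta^{2n}$. Here $e\CV=\CV[1/U_2]$, on which $T$ and $Q_2$ act by \eqref{satake}.
\end{theorem}

We treat the ordinary locus and the polar parts separately, in both cases over $k$.

\begin{lemma}\label{ordlocus}
The map $\ev:\CS[\varpi][1/Q_2]\to\CV^\circ[\p_j,\varpi][1/U_2]$ has cokernel killed by $\delta$ and kernel killed by $\delta^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{identities}(4), we need only consider coefficients $b$ which depend on $v$ modulo $pL$. For such $b$, the function $u\mapsto b(L',f,pu)$ on $L\smallsetminus L'$ is given by a homogeneous polynomial of degree $j-2$ on the line $L/L'$. Summing these polynomials over all $L'$ defines a form $\Theta b\in\CS[\varpi]$, and $\Theta\,\ev=UZ$.

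If $j\ge4$, then $UZ=Q_2$. Also $\ev\,\Theta=U_2$, since the term $L'=L_v$ vanishes at $v$. This proves the lemma for $j\ge4$.

Let $j=2$. Now $b$ is a function $b(L,f,\ell)$ of a line $\ell\subset L/pL$, and $\ev\,\Theta=U_2+\iota$, where
\[
\iota b(L,f,v)=b(L_v,f,pL/pL_v).
\]
Write $\mathrm{tr}\,b\in\CS[\varpi]$ for the sum over all lines. Substitution gives $U_2\iota=U^2(\ev\,\mathrm{tr}-1)$, so
\[
U_2^2-U^2=U_2\,\ev\,\Theta-\ev\,U^2\,\mathrm{tr}.
\]
The image of our map is stable under $U_2^{\pm1}$, $U$ and $U_1=U+Z'$. On the cokernel we therefore have $U^2=U_2^2$. Hence $U$ is invertible there, $Z'=U^{-1}U_2$ commutes with $U$, and $Z'^2=1$. So the cokernel is killed by $(U_2+1)^2-U_1^2=(U^2-1)(Z'^2-1)$.

Since $U_2^{n+1}\ev=U_2\,\ev\,Q_2^n$, the kernel is $\CK[1/Q_2]$, where $\CK=\ker(U_2\,\ev)$. The space $\CK$ is stable under $U$, $T=U+Z$ and $Q_2=UZ+X_2$. For $F\in\CK$, the coefficient of $UZF$ at $(L,f)$ equals $a(L',f)$ for every $L'$. Therefore
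\[
(UZ)^2=U^2,\qquad ZU=(X_2+1)UZ\qquad\text{on }\CK .
\]
Let $\CK_1\subset\CK$ consist of the forms supported on those $f$ which are non-degenerate modulo $p$. It is stable under all these operators and contains $X_2\CK$. On $(\CK/\CK_1)[1/Q_2]$, the operators $U$ and $Z$ commute and $Z^2=1$, so $\delta=0$ as before. On $\CK_1$ we have $U=0$ and $Q_2=X_2$. So $(Q_2-1)\CK_1$ is supported on anisotropic $f$, and is killed by $T$ and by $Q_2+1$. Thus $\delta\CK_1=0$.
\end{proof}

\begin{lemma}\label{polar}
Let $\overline\psi$ be a vector valued polar part over $k$. If a power of $U_2$ kills $\ev\,\overline\psi$, then $\delta Q_2^n\overline\psi=0$ for large $n$.
\end{lemma}

\begin{proof}
Suppose that $j\ge4$. Then $\ev\,Q_2=U_2\,\ev$, so we may assume that $\ev\,\overline\psi=0$. Subtracting a regular series, we choose a representative $\psi$ with $\ev\,\psi=0$. If $L'\not\ni v$, then $pL/pL'$ is spanned by $pv$. So $\widetilde U_2\psi=0$, and $Q_2\psi=U^2\widetilde V_2\psi$. The coefficients of $\widetilde V_2\psi$ are polynomials on $L/L_v$. This means that $\widetilde V_2\psi$ takes values in the line $\omega^j\subset\omega(j,2)$, so it is a scalar series of weight $j$. By Lemma~\ref{cartier}(1), $Q_2$ lowers the order of the pole of $\psi$ whenever that order is positive. We conclude by induction.

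Suppose that $j=2$. As $U_2Q_2=U_2^2$, we may assume that $U_2\overline\psi=0$. The polar parts killed by $U_2$ are stable under $T=U_1+V_1$ and $Q_2$. On them, $Q_2$ acts as the index preserving operator
\[
D=U_1V_1-J=UZ''+X_2 .
\]

We claim that, for $n$ large in terms of the order of the poles, $(D-1)D^{n+1}$ kills every polar part of index divisible by $p$. In such an index, $X_2$ is idempotent, $UX_2=0$ and $UZ''=Z''U$. Hence $UD^n=(UZ'')^nU$. In any index we have $UZ''=U^2V_2$, and $U$ takes poles of order $i$ to poles of order at most $\lceil(i+1)/p\rceil$. So for a form $\eta$ of index divisible by $p$, the form $UD^n\eta$ has at most simple poles once $n$ is large. By Lemma~\ref{cartier}(3), $D^n\eta$ differs by a regular form from some $\eta'$ with $U\eta'=0$. Then $D\eta'=X_2\eta'=D^2\eta'$, which proves the claim.

Put $\overline\psi'=(Q_2-1)Q_2^{n+1}\overline\psi$ with $n$ large. By the claim applied to $\overline\psi$ and to $T\overline\psi$, both $\overline\psi'$ and $T\overline\psi'$ are supported in indices prime to $p$. So $U_1\overline\psi'=0$ and $T\overline\psi'=V_1\overline\psi'$. The right hand side is supported in indices divisible by $p$, so both sides vanish. It follows that $Q_2\overline\psi'=-J\overline\psi'=-\overline\psi'$. Thus $(Q_2+1)^2-T^2$ kills $\overline\psi'$.
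\end{proof}

\begin{proof}[Proof of Theorem~\ref{descent}]
Invert $Q_2$ and $U_2$ throughout. Since $\CS$ is divisible, Lemma~\ref{ordlocus} and induction on $n$ show that $\CS[\varpi^n]\to\CV^\circ[\p_j,\varpi^n]$ has kernel killed by $\delta^{2n}$ and cokernel killed by $\delta^n$. This gives the claim for the kernel.

Given $G\in e\CV[\p_j,\varpi^n]$, write $\delta^nG=\ev\,F$ with $F\in\CS[\varpi^n]$. The polar part of $F$ lies in the kernel of $\ev$ and is killed by $\varpi^n$. By Lemma~\ref{polar} and induction on $n$, it is killed by $\delta^n$. So $\delta^nF$ extends to $X$, by Lemma~\ref{test}.
\end{proof}

\section{Modularity lifting}\label{sec:lifting}

Throughout, $\rbar$ is as in \S\ref{sec:def}.

\begin{theorem}\label{lambda}
If $H_\emptyset\ne0$, then $R^{\min}\to\T_\emptyset$ is an isomorphism, and $M_\emptyset$ is free of rank one over it.
\end{theorem}

\begin{proof}
Choose sets $Q_n$ as in Proposition~\ref{tw}. Let $R^\square_\infty$, $R_\infty$ and $B_\infty$ be the power series rings in $2q-4$ variables over $R_p^\square$, $R_p$ and $B$. Let $S'_\infty$ be the power series ring over $\Lambda'$ in $2q$ diamond variables and $10$ framing variables, and let $\fa$ be the ideal they generate. Put $S_\infty=S'_\infty\otimes_{\Lambda'}\Lambda$.

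We patch as in \cite[\S2]{CG0}, treating the framed modules $M_{Q_n}$ and $M'_{Q_n}$ and the surjections of Theorem~\ref{lowweight} simultaneously. By Lemma~\ref{nonew} and Proposition~\ref{balanced}, we obtain:
\begin{enumerate}
\item[(a)] a $\Lambda'$-algebra map $S'_\infty\to R^\square_\infty$, and a surjection $R_\infty/\fa\to R^{\min}$;
\item[(b)] a $B_\infty$-module $M'_\infty$, finite free over $S'_\infty$, with $M'_\infty/\fa=M'_\emptyset$;
\item[(c)] an $R_\infty$-module $M_\infty$ which is the cokernel of a square matrix over $S_\infty$, with $M_\infty/\fa=M_\emptyset$;
\item[(d)] a $B_\infty$-linear surjection $M'_\infty\to M_\infty\otimes_{R_p}\wR_p$.
\end{enumerate}
We have $\dim R_\infty=2q+11=\dim S_\infty-1$. So $M_\infty$ is torsion over $S_\infty$, and the matrix in (c) is injective. Hence $M_\infty$ is a non-zero maximal Cohen--Macaulay $R_\infty$-module.

\emph{Step 1: $M'_\infty$ is cyclic at the generic points of its support.} By (b), each component of the support surjects onto $\Spec S'_\infty$. It therefore contains a point lying over $\fa$ and a weight $k_1\gg k_2\gg0$. The fibre of $M'_\infty$ there has dimension one, by Proposition~\ref{regular}(3). Now apply semicontinuity.

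\emph{Step 2: $M_\infty$ is cyclic at every closed point $x$ of $\Spec R_\infty[1/p]$ at which $\phi$ is not scalar, unless $x$ lies over a special point.} Choose $\tilde x$ and $\theta$ as in Proposition~\ref{hypersurface}. The completion of $B_\infty$ at $\tilde x$ is $P/\theta$, where $P$ is a power series ring over $E$ in $2q+13$ variables. Let $\widehat M'$ be the completion of $M'_\infty$ at $\tilde x$. By (b), its depth is at least $\dim S'_\infty[1/p]=2q+12$. By Step 1 and Lemma~\ref{fitting}, $\Fitt_1^P(\widehat M')$ contains the derivatives of $\theta$.

By (d), these derivatives map into the ideal generated by $\Fitt_1(M_\infty)$ in the completion of $R_\infty\otimes_{R_p}\wR_p$ at $\tilde x$. If $M_\infty$ were not cyclic at $x$, they would all vanish in $(\wR_p\otimes_{R_p,x}E)_{\tilde x}$. This contradicts the choice of $\tilde x$.

\emph{Step 3: $M_\infty$ is free of rank one.} By Step 2, $M_\infty$ has generic rank one. Being maximal Cohen--Macaulay, it is invertible on the regular locus. So its non-cyclic locus consists of singular points. The part of that locus where $p=0$ or $\phi$ is scalar has codimension at least $4$, by Proposition~\ref{localring}. So does the rest, by Step 2 and Lemma~\ref{special}. Lemma~\ref{parafactorial} now gives $M_\infty\simeq R_\infty$.

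Thus $M_\emptyset$ is free of rank one over $R_\infty/\fa$. This ring acts through the surjections $R_\infty/\fa\to R^{\min}\to\T_\emptyset$, so both are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{lowweight} and \eqref{satake}, the operators $T$ and $Q_2$ act on $H_\emptyset[\p_j]$ through elements of $R_j^{\min}$ with residues $\alpha+\beta$ and $\alpha\beta$. For $j=2$, the residue of $\delta$ is therefore $(\alpha\beta-1)(\alpha^2-1)(\beta^2-1)$. Outside the exceptional case, $\delta$ is thus invertible after applying $e_{\alpha,\beta}$, and Theorem~\ref{descent} gives $H_j\simeq H_\emptyset[\p_j]$. In the exceptional case we have already noted this isomorphism.

So $H_j^\vee=M_\emptyset/\p_j$ in all cases. By Nakayama's lemma, it is non-zero exactly when $H_\emptyset$ is. The theorem follows by reducing Theorem~\ref{lambda} modulo $\p_j$.
\end{proof}

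In the exceptional case, it remains to remove $p$ from the level of a crystalline representation.

\begin{theorem}\label{lowering}
Suppose that $j=2$ and $H_\emptyset\ne0$. Let $r$ be an $\OL$-point of $R_2^{\min}$ which is crystalline at $p$. Then its Hecke eigenvalues, with those of $T$ and $Q_2$ given by \eqref{satake}, occur in $H^0(X_E,\omega^2(-\infty))$.
\end{theorem}

\begin{proof}
We first show that $y=0$ at $r$. Let $D$ be an unramified module. By Kummer theory, the crystalline classes in $H^1(G_p,D(1))$ are the Frobenius invariants of $D\mathbin{\widehat\otimes}(1+p\breve\Z_p)$, where $\breve\Z_p$ is the ring of Witt vectors of $\overline\F_p$. This is an exact functor of $D$. So the extension class of $r|G_p$ lifts to the universal deformation ring of $\phi$. Over that ring $\Sym^2\phi-1$ is injective, so $y=0$ by Lemma~\ref{cocycles}.

Thus $r$ is a point of $R^{\mathrm{cr}}=R_\infty/(s,y)$. This is a power series ring over $\OL$, in which $\delta\equiv\det(\Sym^2\phi-1)$ is non-zero modulo $\varpi$.

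Let $\eta$ be a polynomial over $\OL$ in $T$, $Q_2$ and the $T_{x,i}$ which kills $H^{\mathrm{sph}}_\emptyset$. We must show that $\eta$ vanishes at $r$. Choose the $Q_n$ to avoid the primes occurring in $\eta$. Suppose that $(H^{\mathrm{sph}}_\emptyset)^\vee$ is generated by $m\ge1$ elements over $\OL$. By Lemma~\ref{nonew} and the Cayley--Hamilton theorem, $H^{\mathrm{sph}}_{Q_n}$ is killed by an operator
\[
\eta_n=\eta^m+a_1\eta^{m-1}+\dots+a_m,
\]
with the $a_i$ in the augmentation ideal of $\OL[\Delta_{Q_n}]$. By Theorem~\ref{descent}, $\delta^{2i}\eta_n$ kills $M_{Q_n}/(s,\varpi^i)$ for all $i$ and $n$.

Lift each $\eta_n$ to $R_\infty$, and include these lifts in the patching data. Their limit $\eta_\infty$ maps to $\eta^m$ in $R^{\min}$, and $\delta^{2i}\eta_\infty$ kills $M_\infty/(s,\varpi^i)\simeq R_\infty/(s,\varpi^i)$. As $\delta$ is not a zero divisor in $R^{\mathrm{cr}}/\varpi^i$, the image of $\eta_\infty$ there is zero for every $i$. So $\eta_\infty=0$ in $R^{\mathrm{cr}}$, and $\eta$ vanishes at $r$.

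The eigenvalues of $r$ therefore lie in the support of $(H^{\mathrm{sph}}_\emptyset)^\vee[1/p]$, which is dual to a summand of $H^0(X_E,\omega^2(-\infty))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{char0}]
After conjugating $r$ and enlarging $E$, we may view it as an $\OL$-point of $R_j^{\min}$. By Theorem~\ref{main}, or Theorem~\ref{lowering} in the exceptional case, it comes from a cuspidal eigenform of weight $(j,2)$ and level $K$. If $p\le5$, the component at $x_0$ is an irreducible unramified principal series, by the choice of $x_0$. So the eigenform can be taken of level $N(\rbar)$. By \eqref{satake}, the roots of its Hecke polynomial at $p$ are the eigenvalues of $\phi$ and of $p^{j-1}\phi^{-1}$. These are the eigenvalues of crystalline Frobenius.
\end{proof}

\begin{remark}\label{residual}
Hypothesis (4) of Theorem~\ref{char0} holds whenever $\rbar$ comes from an ordinary cuspidal eigenform in characteristic zero of level $N(\rbar)$ and weight $(j',2)$, with $j'\equiv j\bmod p-1$. Such a form is of general type, so its component at $p$ is an irreducible principal series. This has an ordinary Klingen-fixed vector, and Theorem~\ref{pilloni} gives $H_\emptyset\ne0$.
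\end{remark}

\begin{thebibliography}{BCGP25}

\bibitem[And87]{And} A.~N. Andrianov, \emph{Quadratic forms and Hecke operators}, Grundlehren Math. Wiss. 286, Springer, 1987.

\bibitem[Art04]{Art} J.~Arthur, \emph{Automorphic representations of $\mathrm{GSp}(4)$}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[BCGP21]{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).

\bibitem[BCGP25]{BCGP2} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem[CG18]{CG0} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CG20]{CG} F.~Calegari and D.~Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, Duke Math. J. 169 (2020).

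\bibitem[DP26]{DP} S.~V. Deo and B.~Palvannan, \emph{A minimal modularity lifting theorem for Siegel modular forms}, arXiv:2607.13100.

\bibitem[EZ85]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.

\bibitem[FC90]{FC} G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GT19]{GTa} T.~Gee and O.~Ta\"{\i}bi, \emph{Arthur's multiplicity formula for $\mathrm{GSp}_4$ and restriction to $\mathrm{Sp}_4$}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem[GT05]{GTi} A.~Genestier and J.~Tilouine, \emph{Syst\`emes de Taylor--Wiles pour $\mathrm{GSp}_4$}, Ast\'erisque 302 (2005).

\bibitem[Gri84]{Gri} V.~A. Gritsenko, \emph{The action of modular operators on the Fourier--Jacobi coefficients of modular forms}, Math. USSR Sb. 47 (1984).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

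\bibitem[Hid02]{Hid} H.~Hida, \emph{Control theorems of coherent sheaves on Shimura varieties of PEL type}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[LS14]{LS} K.-W. Lan and B.~Stroh, \emph{Relative cohomology of cuspidal forms on PEL-type Shimura varieties}, Algebra Number Theory 8 (2014).

\bibitem[Man21]{Man} J.~Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).

\bibitem[Mok14]{Mok} C.~P. Mok, \emph{Galois representations attached to automorphic forms on $\mathrm{GL}_2$ over CM fields}, Compos. Math. 150 (2014).

\bibitem[Pil12a]{Pil1} V.~Pilloni, \emph{Sur la th\'eorie de Hida pour le groupe $\mathrm{GSp}_{2g}$}, Bull. Soc. Math. France 140 (2012).

\bibitem[Pil12b]{Pil2} V.~Pilloni, \emph{Modularit\'e, formes de Siegel et surfaces ab\'eliennes}, J. Reine Angew. Math. 666 (2012).

\bibitem[Pil20]{Pil3} V.~Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. 169 (2020).

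\bibitem[RS07]{RS} B.~Roberts and R.~Schmidt, \emph{Local newforms for $\mathrm{GSp}(4)$}, Lecture Notes in Math. 1918, Springer, 2007.

\bibitem[Wie14]{Wie} G.~Wiese, \emph{On Galois representations of weight one}, Doc. Math. 19 (2014).

\end{thebibliography}

\end{document}
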